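# The blow-up set of the subcritical semilinear heat equation is a countable union of smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a solution of $\partial_tu=\Delta u+|u|^{p-1}u$ in $\mathbb R^N$, with $p>1$ and $(N-2)p<N+2$, which blows up in finite time. We prove that its blow-up set is equal to a countable union of $\mathcal C^\infty$ submanifolds. Nothing is assumed on the dimension, on the blow-up profiles or on the set itself. In particular, the Hausdorff dimension of the blow-up set is an integer, and the set is never a Cantor set. We encode the unstable modes of the solution in a Gevrey map. We then show that every algebraic relation between its Taylor coefficients at a blow-up point persists along the manifold which these relations define.

## 1. Introduction

We study the Cauchy problem
$$
\partial_tu=\Delta u+|u|^{p-1}u,\qquad u(0)=u_0\in L^\infty(\mathbb R^N),\qquad p>1,\quad (N-2)p<N+2. \tag{1.1}
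$$
Suppose that $u$ blows up at a finite time $T$. Its blow-up set $S$ is the closed set of points $a$ such that $u$ is unbounded in every neighborhood of $(a,T)$.

By the work of Filippas, Kohn, Liu and Velázquez [FK, FL, V1], a solution which depends on $x$ has one of two behaviors at $a\in S$, up to a rotation and a change of sign.

- *Case 1 (nondegenerate rate).* For some $\ell\in\{1,\dots,N\}$, locally uniformly in $\xi$,
$$
(T-t)^{\frac1{p-1}}u\big(a+\xi\sqrt{(T-t)|\log(T-t)|},t\big)\to\Big(p-1+\tfrac{(p-1)^2}{4p}\sum_{i\le \ell}\xi_i^2\Big)^{-\frac1{p-1}}. \tag{1.2}
$$
- *Case 2 (degenerate rate).* The profile appears at the scale $(T-t)^{1/m}$, with $m\ge4$ even, and involves a nonnegative form of degree $m$. Then (1.2) holds with $\ell=0$.

Much less is known about the shape of $S$. In one dimension, blow-up points are isolated [CM]. Finite sets [Me] and spheres [GK] occur as blow-up sets. Velázquez [V2] proved that $S$ has locally finite $(N-1)$-dimensional measure unless $u$ is independent of $x$.

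The known regularity theorems have two hypotheses: Case 1 holds, and $S$ is already known to contain a continuum of the largest possible dimension $N-\ell$. Under these hypotheses Zaag proved that $S$ is a $\mathcal C^1$ manifold, and a $\mathcal C^2$ manifold if $\ell=1$ [Z1, Z2, Z3]. Ghoul, Nguyen and Zaag [GNZ] obtained $\mathcal C^2$ regularity for all $\ell$. In Case 2 with $N=2$, Merle and Zaag [MZ3] found restrictions on the way blow-up points can accumulate. None of these results decides whether $S$ can be a Cantor set or can have fractional dimension.

Our main result removes both hypotheses.

**Theorem 1.1 (Structure of the blow-up set).** *Let $N\ge1$ and let $u$ be any solution of (1.1) which blows up in finite time. Then*
$$S=\bigcup_{j}Y_j,$$
*where the union is at most countable and each $Y_j$ is an embedded $\mathcal C^\infty$ submanifold of $\mathbb R^N$ without boundary, possibly a point.*

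The main point is the equality: the manifolds consist of blow-up points. This is what gives the following consequences.

**Corollary 1.2.**

1. *For each open set $U$ meeting $S$, the Hausdorff dimension of $S\cap U$ is an integer.*
2. *The points near which $S$ is a $\mathcal C^\infty$ manifold form a dense, relatively open subset of $S$.*
3. *All but countably many blow-up points lie in the interior of a smooth arc of blow-up points. In particular, a totally disconnected blow-up set is countable.*

Items 1 and 3 are immediate. For item 2, write each $Y_j$ as a countable union of compact sets and apply Baire's theorem in $S$.

The first part of the proof also gives a statement at every nondegenerate point.

**Theorem 1.3 (Smoothness at nondegenerate points).** *If (1.2) holds at $a$ with $\ell\ge1$, then near $a$ the set $S$ is contained in a $\mathcal C^\infty$ manifold of dimension $N-\ell$. In particular, under the hypotheses of [GNZ], $S$ is a $\mathcal C^\infty$ manifold near $a$.*

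**Remark 1.4.** We do not prove that the union in Theorem 1.1 is locally finite, and we do not determine which manifolds occur.

For mean curvature flow, Sun, Wang and Xue [SWX] showed that cylindrical singular sets are contained in $\mathcal C^{2,\alpha}$ manifolds. Fang, Han and Wang [FHW] proved that a singularity of a mean convex flow with a one-dimensional axis is isolated or lies on an analytic arc of singularities. That conclusion is stronger than ours, but it concerns a single degenerate direction. Tsiamis [Ts] obtained Cantor singular sets for smooth ambient metrics, so one should expect the analyticity of the equation to be essential.

Let us describe the proof. As in [Z2, NZ, GNZ], we compare $u$ with non-explicit solutions. For each point $z$ we compute the correction of the $N+1$ unstable modes which would make $z$ a blow-up point. This correction is holomorphic on balls of radius $c/n$, up to an error $e^{-cn}$. That gives Gevrey regularity and Theorem 1.3. It does not give Theorem 1.1, since a Gevrey function can vanish on an arbitrary closed set.

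The algebraic relations between the Taylor coefficients of the correction at a blow-up point define a manifold $Y$. We improve the error along $Y$ from $e^{-cn}$ to $\exp(-e^{cn})$. An error of this size survives $c'n$ steps of analytic continuation, each of length $c/n$, and these steps cover a distance independent of $n$. This is the threshold of Denjoy's quasi-analytic class $(k\log k)^k$.

The obstacle is that other pieces of $S$, and near misses, may accumulate on $Y$. A complex translation along $Y$ would then meet singularities. We use instead a Lipschitz deformation of $\mathbb R^N$ in $\mathbb C^N$ which carries all these pieces along. Its construction draws on Mostowski's Lipschitz equisingularity [Mo], on the use of integral dependence by Teissier [Te] and Gaffney [Ga], and on a selection theorem of Fefferman and Shvartsman [FS]. The reduction to finitely many unstable modes goes back to [BK, MZ1]. Holomorphic extension along the axis is also used in [FHW].

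Section 2 states the main steps and derives the theorems from them. The proofs of these steps are in Section 3.

## 2. Setting of the problem and strategy of the proof

The proof has three parts. Part 1 constructs the Gevrey map. Part 2 defines $Y$ and the vector fields which generate the deformation. Part 3 continues the relations along $Y$.

**Notation.** The positive constants $c,C,\nu$ may change from line to line. They do not depend on the large parameter $n$. The symbol $\mathcal O$ denotes a quantity bounded by $Ce^{-\nu n}$. The dot product on $\mathbb C^N$ is bilinear, and $\langle y\rangle=(1+|y|^2)^{1/2}$. We fix a smooth radial cutoff $\chi$, equal to $1$ on $B_1$ and to $0$ outside $B_2$.

We often use the two-constants theorem. Let $f$ be holomorphic on a product of balls with real center, with $|f|\le K$, and let $|f|\le\delta\le K$ at the real points of a concentric product. Then $|f|\le K^{1-c}\delta^c$ on every smaller concentric product. The exponent depends only on the dimension and the ratios of the radii, and $c=19/20$ is allowed if the last product is small enough.

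We write functions in terms of $\tau=T-t$, so that $\partial_t=-\partial_\tau$, and we put $s=-\log\tau$. Let $q=p/(p-1)$. Where $u>0$, the function $\theta=1/((p-1)u^{p-1})$ solves
$$
\mathcal E(\theta):=\partial_t\theta-\Delta\theta+q\mathcal Q(\theta)+1=0,\qquad \mathcal Q(\theta)=\frac{\nabla\theta\cdot\nabla\theta}{\theta}.
$$
If $v=\vartheta_1-\vartheta_2$ and $\omega_i=\nabla\vartheta_i/\vartheta_i$, then
$$
\mathcal Q(\vartheta_1)-\mathcal Q(\vartheta_2)=(\omega_1+\omega_2)\cdot\nabla v-(\omega_1\cdot\omega_2)v=\mathcal Q'(\vartheta_2)v+\frac{(\nabla v-\omega_2v)^2}{\vartheta_1}. \tag{2.1}
$$

**Lemma 2.1 (ODE behavior, after Merle and Zaag).** *Fix a blow-up point and $L,\varepsilon>0$. After a change of sign, a translation of this point to $0$ and a parabolic rescaling, $\theta$ is positive on $B_{10L}\times(0,2]$ and*
$$
\theta^{j/2-1}|\nabla^j\theta|\le\varepsilon(\theta)\le\varepsilon\quad(1\le j\le10),\qquad\text{where }\varepsilon(r)\to0\text{ as }r\to0. \tag{2.2}
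$$

*Proof.* We recall the argument of [MZ2], which uses three facts.

- One has $|u|\le C\tau^{-1/(p-1)}$ [GMS].
- At $a\in S$, $\tau^{1/(p-1)}u(a+\sqrt\tau y)\to\pm\kappa$ locally uniformly, where $\kappa=(p-1)^{-1/(p-1)}$. Moreover, smallness of the Gaussian weighted energies centered near a point gives a uniform bound near that point [GK].
- A solution on $\mathbb R^N\times(-\infty,0)$ bounded by $C|t|^{-1/(p-1)}$ is independent of $x$ [MZ2].

Take the sign $+$, and let $(x_j,t_j)\to(a,T)$. There are times $t_j^0\le t_j$, tending to $T$, at which $\tau^{1/(p-1)}u(x_j)\to\kappa$. Let $t_j'$ be the first time in $[t_j^0,t_j]$ at which this quantity equals $\kappa/2$, or $t_j'=t_j$ if there is none. Rescale about $(x_j,T)$ so that $t_j'$ becomes $-1$. A subsequence converges smoothly, for negative times, to a positive solution independent of $x$.

If $t_j'<t_j$, this limit is bounded up to time $0$. The energy criterion then shows that the convergence is smooth up to time $0$. In both cases $\theta$ and the left side of (2.2) tend to zero at $(x_j,t_j)$. Compactness and scaling give the lemma. ∎

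We fix $L$ large and $\varepsilon$ small, depending on $N$ and $p$. By (2.2), $\partial_\tau\theta=1+O(\varepsilon(\theta))$. Hence $\theta^*=\lim_{\tau\to0}\theta$ exists and is continuous, and $S=\{\theta^*=0\}$ in $B_{10L}$. We say that $a\in\overline B_1$ has **depth $n$** if $\theta^*(a)\le e^{-5n}$.

### 2.1. Part 1: A Gevrey map which detects blow-up

Let $\mathbb B=B_{8L}$. Choose a nonnegative $g\in\mathcal C_c^\infty(\frac12,1)$ with integral $1$, and put $G=g(\tau)\chi(x/L)$. For a **control** $\beta=(\alpha,\xi,\lambda)\in\mathbb C\times\mathbb C^N\times\mathbb C^N$, consider
$$
\mathcal E(\vartheta)=-G\,(\alpha+\xi\cdot x),\qquad \mathcal E'(\vartheta)h=G\,(x-\lambda), \tag{2.3}
$$
with $(\vartheta,h)=(\theta,0)$ at $\tau=1$ and on $\partial\mathbb B$. Here $h$ has $N$ components. We set
$$P=\alpha+\lambda\cdot\xi .$$
The purpose of $\lambda$ is to make $P$ the coefficient of the fastest unstable mode.

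Let $A$ be large and $\varepsilon_0$ small. They depend only on $N,p$ and are chosen before $L,\varepsilon$. For real $z$, put $y=(x-z)/\sqrt\tau$ and
$$D_n(z)=\{(x,\tau)\in\overline{\mathbb B}\times[e^{-n},1]:\ |y|^2\le An\}.$$
A real solution of (2.3) on $D_n(z)$ is **trapped**, with constant $K\ge1$, if
$$
\vartheta\ge\tau/2,\qquad\sqrt\tau|\nabla\vartheta|\le\varepsilon_0\vartheta,\qquad \vartheta/\tau+|h|/\sqrt\tau+|\nabla h|\le K\langle y\rangle^8 .
$$
No boundary condition is imposed on $|y|^2=An$.

**Proposition 2.2 (Uniqueness of the control).** *Let $n$ be large.*

*(i) The controls of two solutions trapped on $D_n(z)$ differ by at most $CK^2e^{-\nu n}$. This remains true if the same additional sources are put in both systems and the initial data differ by at most $e^{-n}$ in $\mathcal C^1$. The constants are independent of $L$.*

*(ii) If $\beta$ is the control of a solution trapped on $D_n(z)$, then*
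$$\theta^*(z)\le Ke^{-s}+Ce^{Cs}\big(|\alpha|+|\xi|+Ke^{-n}\big)\qquad(0\le s\le n).$$

**Proposition 2.3 (Existence of the control).** *Let $a$ have depth $n$, with $n$ large. There is a holomorphic map $\beta_{a,n}$ on $\{|z-a|<c_0/n\}$ with the following properties.*

*(i) For real $z$, $\beta_{a,n}(z)$ is the control of a solution trapped on $D_n(z)$ with constant $C$.*

*(ii) $|\partial^{\mathbf j}\beta_{a,n}|\le C^{|\mathbf j|+1}(|\mathbf j|!)^2$ for every multi-index $\mathbf j$.*

*(iii) $(\alpha,\xi)(a)=0$, $\ d\alpha+\lambda\cdot d\xi=\mathcal O$ and $|\nabla\lambda-I|\le\frac12$. Thus $dP=\xi\cdot d\lambda+\mathcal O$.*

*(iv) There is $\boldsymbol\beta\in\mathcal C^\infty(\mathbb R^N)$, independent of $a$ and $n$, such that each derivative of $\boldsymbol\beta-\beta_{a,n}$, including the one of order zero, is $\mathcal O$ at real points.*

*(v) Let $\mathbf P$ be the function $P$ associated with $\boldsymbol\beta$. At $a\in S\cap B_1$ we have $\mathbf P=0$ and $\nabla\mathbf P=0$, and the rank of $\nabla^2\mathbf P$ is the integer $\ell$ in (1.2).*

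*Proof of Theorem 1.3.* By (v), some $\ell$ components of $\nabla\mathbf P$ have independent differentials at $a$, and they vanish on $S$. Their common zero set is the required manifold. If $S$ is a manifold of the same dimension, the two coincide near $a$. ∎

### 2.2. Part 2: Algebraic relations and a geometric constraint

Let $\mathcal A$ be the ring of polynomials with rational coefficients in the symbols $\partial^{\mathbf j}\beta_i$. It is countable. For $f\in\mathcal A$ and a smooth map $b$, we denote by $f[b]$ the resulting function. We say that $f$ has **size** at most $M$ if its order and its degree are at most $M$, and the absolute values of its coefficients have sum at most $e^M$.

Fix $a_0\in S\cap B_{1/2}$, with its integer $\ell$. From now on constants may depend on $a_0$. Let
$$\mathfrak p=\{f\in\mathcal A:\ f[\boldsymbol\beta](a_0)=0\}.$$
Choose a longest family $\phi=(\phi_1,\dots,\phi_{N-d})$ in $\mathfrak p$ such that the functions $\phi_i[\boldsymbol\beta]$ have independent differentials at $a_0$. Near $a_0$,
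$$Y=\{\phi[\boldsymbol\beta]=0\}$$
is a smooth manifold of dimension $d$. We shall prove that it lies in $S$ near $a_0$. We may assume $d\ge1$.

Write $Y$ as a graph $w\mapsto\gamma(w)$ over $d$ of the coordinates, denoted $w=\operatorname{pr}x$. Let $\mathsf D\in\mathcal A\setminus\mathfrak p$ be the Jacobian of $\phi$ in the other coordinates. Let $V_1,\dots,V_d$ be the vector fields with coefficients in $\mathsf D^{-1}\mathcal A$ such that $V_j\phi=0$ and $V_jw_i=\delta_{ij}$. Since $\phi$ is a longest family,
$$
V_j\,\mathfrak p\subset\mathsf D^{-1}\mathfrak p. \tag{2.4}
$$

Let $\mathcal F\subset\mathfrak p$ be the finite set consisting of $P$, the $\partial_iP$, the $\phi_i$ and the minors of order $\ell+1$ of $\nabla^2P$. Put $M=n^{C_*}$, with $C_*$ a large constant. A point $a$ in a small fixed neighborhood of $a_0$ is **$n$-good** if it has depth $M^4$ and
$$|f[\beta_{a,M^4}](a)|\le e^{-M}\qquad\text{for all }f\in\mathfrak p\text{ of size at most }M.$$

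**Proposition 2.4 (Lipschitz vector fields).** *Let $a$ be $n$-good, with $n$ large. On the complex ball $|z-a|<c/n$ there are $\mathbb C^N$-valued vector fields $X_1,\dots,X_d$, with Lipschitz constant $C$, such that*
$$
X_j(a)=V_j[\beta_{a,n}](a)+\mathcal O,\qquad |X_j\cdot\nabla f[\beta_{a,n}]|\le C|f[\beta_{a,n}]|+\mathcal O\quad(f\in\mathcal F).
$$

### 2.3. Part 3: Continuation along $Y$ and conclusion of Theorem 1.1

**Proposition 2.5 (Doubly exponential accuracy).** *For large $n$ there are numbers $\varrho=c/n$, $\ n^\sharp=e^{cn}\le e^{n/2}$ and $\delta\in[e^{-n},1/n]$ with the following property. Let $a$ be $n$-good. There are uniformly bounded holomorphic maps $\gamma^\sharp(w)$ and $\beta^\sharp_w(z)$, defined for $|w-\operatorname{pr}a|<\varrho$ and $|z-\gamma^\sharp(w)|<\delta$, and real at real points, such that*
$$\operatorname{pr}\gamma^\sharp(w)=w,\qquad\phi[\beta^\sharp_w](\gamma^\sharp(w))=0 .$$
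*Moreover, for real $w$ and $z$:*

*(i) $|\gamma^\sharp(w)-\gamma(w)|\le\delta/10$, and $\phi[\beta^\sharp_w]-\phi[\boldsymbol\beta]=\mathcal O$ in $\mathcal C^1$;*

*(ii) $\beta^\sharp_w(z)$ is the control of a solution trapped on $D_{n^\sharp}(z)$ with constant $e^n$.*

*Proof of Theorem 1.1.* Fix a large $n$. For an $n$-good point $a$ and $f\in\mathfrak p$ of size at most $M$, put
$$F_{a,f}(w)=f[\beta_w^\sharp](\gamma^\sharp(w)).$$
This function is holomorphic for $|w-\operatorname{pr}a|<\varrho$. By Cauchy's estimates, $|F_{a,f}|\le e^{M^3}$.

We shall use the following comparison, for $M^4\le n'\le n^\sharp$. Let two bounded holomorphic maps on a ball of radius $e^{-2n}$ differ by $O(e^{-\nu n'})$ at real points. Let $f\in\mathcal A$ have size at most $(n')^{1/4}$. Evaluate $f$ on these two maps, at two points within $O(e^{-\nu n'})$ of the center. Then the values differ by $O(e^{-\nu n'})$, with a smaller $\nu$. Indeed, the two-constants theorem applies, and Cauchy's estimates lose at most a factor $\exp(Cn\sqrt{n'})$.

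By Proposition 2.2(i), the comparison applies to any two of our controls which are trapped on $D_{n'}$. By the implicit function theorem, the corresponding zeros of $\phi$ with a given projection are also $O(e^{-\nu n'})$ apart.

*Step 1: the starting point.* Comparing $\beta_{a_0,n'},\beta_{a_0,2n'},\dots$ in the same way and summing, we see that the derivatives of $\beta_{a_0,n'}-\boldsymbol\beta$ at $a_0$ of order at most $\sqrt{n'}$ are $O(e^{-\nu n'})$. In particular $a_0$ is $n$-good.

By (2.4), $V^{\mathbf j}f=\mathsf D^{-2|\mathbf j|}f_{\mathbf j}$, where $f_{\mathbf j}\in\mathfrak p$ has size at most $(M+|\mathbf j|)^C$. Restrict $f[\beta_{a_0,n^\sharp}]$ to $\{\phi[\beta_{a_0,n^\sharp}]=0\}$ and regard it as a function of $w$. It follows that its derivatives at $\operatorname{pr}a_0$ of order at most $(n^\sharp)^c$ are $O(e^{-\nu n^\sharp})$. This function differs from $F_{a_0,f}$ by $O(e^{-\nu n^\sharp})$ for real $|w-\operatorname{pr}a_0|<e^{-2n}$. So the same bound holds for the derivatives of $F_{a_0,f}$.

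Taylor's formula now gives the following statement, with $a=a_0$ and $E=E_0=e^{c'n}\le\sqrt{n^\sharp}$:
$$
|F_{a,f}(w)|\le e^{-E}\quad\text{for }|w-\operatorname{pr}a|\le\varrho/2\text{ and all }f\in\mathfrak p\text{ of size at most }M. \tag{2.5}
$$

*Step 2: one step of continuation.* Suppose that $a$ is $n$-good and satisfies (2.5), with $M^5\le E\le E_0$. Let $w'$ be real, with $|w'-\operatorname{pr}a|\le\varrho/4$, and put $a'=\gamma^\sharp(w')$.

The symbols $\alpha,\xi_i$ belong to $\mathfrak p$. So Proposition 2.2(ii), with $s=6M^4$, shows that $a'$ has depth $M^4$. The comparison with $n'=M^4$ then shows that $a'$ is $n$-good, provided $w'$ stays in a fixed neighborhood of $\operatorname{pr}a_0$.

The comparison with $n'=n^\sharp$ gives $|F_{a',f}|\le2e^{-E}$ for real $|w-w'|\le\varrho/4$. By the two-constants theorem, (2.5) holds at $a'$ with $c_*E$ in place of $E$. Here $c_*\in(0,1)$ depends only on $d$.

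*Step 3: conclusion.* We have $c_*^jE_0\ge M^5$ for $j\le c''n$. Step 2 can therefore be repeated $c''n$ times, with steps of length $\varrho/4=c/(4n)$. Hence there is $r_0>0$, independent of $n$, such that for $|w-\operatorname{pr}a_0|<r_0$ the point $\gamma(w)$ is within $1/n$ of a point of depth $n$. Letting $n\to\infty$ gives $\gamma(w)\in S$.

For each finite family $\phi$ in $\mathcal A$, let $Y_\phi$ be the manifold of regular zeros of $\phi[\boldsymbol\beta]$. We have shown that every point of $S\cap B_{1/2}$ lies in the interior of $S\cap Y_\phi$ relative to $Y_\phi$, for some $\phi$. These interiors form a countable family of smooth manifolds contained in $S$. Countably many neighborhoods from Lemma 2.1 cover $S$. ∎

## 3. Proofs of Propositions 2.2–2.5

In each argument we translate the base point to $0$. This leaves $P$ and $\xi$ unchanged. The ball $\mathbb B$ and the cutoffs of size $L$ are then slightly off center, which plays no role. We write
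$$y=x/\sqrt\tau,\qquad W_k=(\tau+|x|^2)^{k/2},\qquad\sigma=\log_+(1/W_2).$$

### 3.1. Linear tools and uniqueness of the control

Let $\mathcal P=\partial_t-\Delta-B\cdot\nabla-V$ have real coefficients, with $\sqrt\tau|B|+\tau|V|\le\frac14$. Solutions are assumed to vanish on $\partial\mathbb B$.

**Localization.** Suppose that $\mathcal Pv=f$ for $|y|\le R$, with $|v|\le K$ and $|f|+|v(\cdot,1)|\le\delta$. Since $e^{Cs+|y|^2/8}$ is a supersolution,
$$
|v|\le Ce^{Cs}\big(\delta+Ke^{(|y|^2-R^2)/8}\big). \tag{3.1}
$$

**Forward estimate.** Call a positive function $F$ temperate if $F(x',\tau)\le CF(x,\tau)\langle(x-x')/\sqrt\tau\rangle^C$. Suppose that $V=0$, $|\mathcal Pv|\le\bar f$ and $|v(\cdot,\tau_*)|\le\bar v(\cdot,\tau_*)$, with $\bar f,\bar v$ temperate. Then, for $\tau\le\tau_*$,
$$
|v(x,\tau)|\le C\bar v(x,\tau_*)+C\int_\tau^{\tau_*}\bar f(x,\tau')\,d\tau'. \tag{3.2}
$$
This follows from the Feynman–Kac formula. Indeed, the diffusion started at $(x,\tau)$ differs at time $\tau'$ from a Brownian motion by at most $\sqrt{\tau'}$. If $V\ne0$, the estimate holds with an additional factor $e^{s/4}$.

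The function $\theta_\tau=1+O(\varepsilon)$ solves $\mathcal E'(\theta)\theta_\tau=0$. Dividing the unknown by $\theta_\tau$ turns $\mathcal E'(\theta)$ into an operator $\mathcal P$ with
$$
V=0,\qquad B=2\nabla\theta_\tau/\theta_\tau-2q\nabla\theta/\theta,\qquad b:=\sqrt\tau B=O(\varepsilon). \tag{3.3}
$$
Hence (3.2) holds for $\mathcal E'(\theta)$ without the additional factor.

**Spectral estimates.** Put $\|Z\|=\sup\langle y\rangle^{-8}|Z|$ and $\|Z\|_1=\|Z\|+\|\nabla Z\|$. For $k\in\{1,2\}$, the substitution $Z(y,s)=\tau^{-k/2}v$ turns the heat equation into $\partial_sZ=\mathcal L_kZ$, where
$$\mathcal L_k=\Delta-\tfrac12y\cdot\nabla+\tfrac k2 .$$
Let $\Pi_{<k},\Pi_k,\Pi_{>k}$ be the projections on Hermite polynomials of the indicated degrees, and put $Z^\perp=Z-\Pi_kZ$. By Mehler's formula,
$$\|e^{s\mathcal L_k}\Pi_{>k}Z\|_1\le Ce^{-s/2}\min\big(\|Z\|_1,(1+s^{-1/2})\|Z\|\big).$$

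Let $\partial_sZ=\mathcal L_kZ+F$ on $[0,n]$, and let $\varepsilon_1$ be a small constant. Integrate $\Pi_{>k}Z$ forward and $\Pi_{<k}Z$ backward. If $\|F\|\le\varepsilon_1\|Z^\perp\|_1+\mu(s)$, this gives
$$
\|Z^\perp(s)\|_1\le C\Big(e^{-s/3}\|Z(0)\|_1+e^{-(n-s)/3}\|\Pi_{<k}Z(n)\|+\sup_{s'}e^{-|s-s'|/3}\mu(s')\Big). \tag{3.4}
$$

Next let $\pi$ be a polynomial of degree less than $k$. If $\|F-\tau^{1-k/2}g(\tau)\pi(x)\|\le\varepsilon_1(\|Z\|_1+|\pi|)+\mu$, then
$$
|\pi|\le C\big(\|Z(0)\|_1+e^{-n/3}\|\Pi_{<k}Z(n)\|+\sup\mu\big). \tag{3.5}
$$
To see this, add $\pi\int_0^\tau g$ to $v$. This removes the source $g\pi$ and adds $\pi$ to the initial value. It changes neither $\Pi_{\ge k}Z(0)$ nor $Z(n)$. Now estimate $\sup e^{-s/3}\|Z\|_1$ by integrating $\Pi_{\ge k}Z$ forward and $\Pi_{<k}Z$ backward.

**Lemma 3.1.** *Let $\sqrt\tau|B|+\tau|V|\le C\varepsilon_0$, and let $\mathcal Pv=G\pi+f$ on $D_n(0)$, with $\deg\pi<k$. If*
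$$|f|+\|v(\cdot,1)\|_{\mathcal C^1}\le\delta,\qquad|v|\le K\tau^{k/2-1/4}\langle y\rangle^8,$$
*then $|\pi|\le C(\delta+Ke^{-n/12})$ for large $n$.*

*Proof.* Extend the coefficients and the data to $\mathbb B\times[e^{-n},1]$, and let $\tilde v$ be the solution there. By (3.2), $|\tilde v|\le Ce^{s/4}(\delta+|\pi|\langle x\rangle)$. Put $Z=\tau^{-k/2}\chi(x/L)\tilde v$. The cutoff errors are supported in $|y|\ge Le^{s/2}/2$, so their norm is at most $CL^{-1}e^{-s}(\delta+|\pi|)$.

Apply (3.1) to $v-\tilde v$ and integrate against the Gaussian. For large $A$ we get
$$\|\Pi_{<k}Z(n)\|\le CKe^{n/4}+Ce^{-n}(\delta+|\pi|).$$
Now use (3.5). ∎

*Proof of Proposition 2.2.* By (2.1), Lemma 3.1 applies to $v=\vartheta-\vartheta'$ with $k=2$. So the two pairs $(\alpha,\xi)$ differ by at most $CKe^{-n/12}$. By (3.1) and local gradient estimates, $|v|+|\nabla v|\le CKe^{Cs-n/13}$ on $D_{n/4}$.

The equation for $h-h'$ therefore has the source $G(\lambda'-\lambda)+O(K^2e^{Cs-n/14})$. Apply Lemma 3.1 with $k=1$ on $D_{cn}$, for a small $c$. This proves (i). For (ii), apply (3.1) to $\vartheta-\theta$. ∎

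### 3.2. Behavior at points of large depth and a sharp linear estimate

Let $0$ have depth $n$. Put $\psi=\chi(x/L)(\theta/\tau-1)$, and define a symmetric matrix $H(s)$ by
$$\Pi_2\psi=\tfrac12y\cdot Hy-\operatorname{tr}H .$$
The next lemma is a finite-time form of the analysis in [FK, FL, V1].

**Lemma 3.2.** *For $0\le s\le2n$,*
$$
|H|\le\frac C{1+s},\qquad\|\psi^\perp\|_1\le\frac C{(1+s)^2},\qquad H'=-2qH^2+O((1+s)^{-3}), \tag{3.6}
$$
$$
|b|\le\frac{C\langle y\rangle^8}{1+s},\qquad b=-2qHy+O\big((1+s)^{-3/2}\langle y\rangle^C\big). \tag{3.7}
$$
*For $s\le n$ we have $H\ge-C(1+s)^{-3/2}-C/n$.*

*Proof.* For $s\le4n$, the function $\psi$ and its derivatives up to order $10$ are bounded by $C\varepsilon\langle y\rangle^2$. Up to a cutoff error of norm $C\varepsilon e^{-s}$,
$$\partial_s\psi=\mathcal L_2\psi-q|\nabla\psi|^2/(1+\psi).$$
The nonlinear term is at most $C\min(|\nabla\psi|^2,\varepsilon|\nabla\psi|)$. Hence its norm is at most $C|H|^2+C\varepsilon\|\psi^\perp\|_1$.

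Put $d(s)=1+\min(s,4n-s)$, $\mathcal M=\max(d|H|)$ and $\bar H=\min(\varepsilon,\mathcal M/d)$. By (3.4) and projection on the quadratic modes,
$$\|\psi^\perp\|_1\le C\bar H^2+C\varepsilon e^{-d/3},\qquad H'=-2qH^2+O(\bar H^3+\varepsilon e^{-d/3}).$$

Suppose that $\mathcal M$ is large and is attained at $s_1$. Let $H_1=|H(s_1)|$. For $|s-s_1|\le d(s_1)/2$ we have $|H|\le2H_1$, and the error in the last equation is at most $C\varepsilon H_1^2$. The eigenvalue of largest modulus at $s_1$ then satisfies $\mu'\le-q\mu^2$ as long as $|\mu|\ge H_1$. In one of the two time directions, its modulus exceeds $2H_1$ within a time $C/H_1=Cd(s_1)/\mathcal M$. This is a contradiction, and (3.6) follows.

By interpolation, $\|\nabla^3\psi^\perp\|\le C(1+s)^{-3/2}$. Inserting $\theta_\tau=1-\Delta\theta+q\mathcal Q(\theta)$ in (3.3) gives (3.7).

Finally, let an eigenvalue satisfy $\mu(s)\le-C(1+s)^{-3/2}$ at some $s\le n$, with $C$ large. Then $\mu'\le-q\mu^2$ up to time $2n$. Since $\mu$ stays finite, $\mu(s)\ge-1/(qn)$. ∎

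The next estimate must hold without any loss in $n$.

**Lemma 3.3.** *Let $0$ have depth $n$. Consider one of the following cases.*

- *(I) $k\in\{1,2\}$, $\ W=W_k$ and $\Lambda=n$.*
- *(II) $k=2$, $\ W=W_2(1+\sigma/J)^{-3/2}$ and $\Lambda=J+\sigma$, where $J\ge1$ and $H(s)\ge\frac7{16q(J+s)}$ on $[0,n]$.*

*Put $\mathsf k=\Lambda\langle y\rangle^2/(\Lambda+\langle y\rangle^2)^2$. Let $v_0$ have compact support in $\mathbb B$, and suppose that*
$$|v_0|+|\nabla v_0|\le W(\cdot,1),\qquad|f|\le W(1+\mathsf k/\tau).$$
*There is a polynomial $\pi$ of degree less than $k$, depending linearly on $(v_0,f)$, such that the solution of*
$$\mathcal E'(\theta)v=f+G\pi,\qquad v(\cdot,1)=v_0,\qquad v|_{\partial\mathbb B}=0$$
*satisfies $|v|\le CW$ for $\tau\ge e^{-n}$. Moreover,*
$$
|\pi|\le C\sup\langle x\rangle^{-5}(|v_0|+|\nabla v_0|)+C\sup\tau^{1-k/2}\langle y\rangle^{-5}|f|\le C. \tag{3.8}
$$
*The constants are independent of $n,J,L,\varepsilon$.*

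*Proof.* Put $Z=\tau^{-k/2}\chi(x/L)v/\theta_\tau$. We determine $\pi$ by the condition $\Pi_{<k}Z(n)=0$.

Suppose that this condition holds and that the two suprema in (3.8) are at most $1$. By (3.2), $|v|\le C\tau^{k/2}\langle y\rangle^5+C|\pi|\langle x\rangle$ for $|x|\ge1$. The cutoff errors thus have norm at most $Ce^{-s}(1+|\pi|/L)$, and (3.5) gives (3.8). For zero data this shows that $\pi\mapsto\Pi_{<k}Z(n)$ is injective. Hence $\pi$ exists and is unique.

In case (I) put $\varphi=1$ and $\Lambda_s=n$. In case (II) put $\varphi=(1+s/J)^{-3/2}$ and $\Lambda_s=J+s$. Since $\sigma\ge s-2\log\langle y\rangle$,
$$\partial_sZ=\mathcal L_kZ+b\cdot\nabla Z+F,\qquad\|F\|\le C\varphi\,(e^{-s/2}+1/\Lambda_s).$$
Let $Q=\Pi_kZ$ and $\mathcal M=\sup|Q|/\varphi$, where $|Q|$ is the Gaussian $L^2$ norm. The two bounds on $b$ in (3.3) and (3.7) give $\|b\cdot\nabla Q\|\le C(1+s)^{-1/2}|Q|$. By (3.4),
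$$\|Z^\perp\|_1\le C\varphi\big(\mathcal M(1+s)^{-1/2}+1/\Lambda_s+e^{-s/4}\big).$$

On Hermite polynomials of degree $k$, the operator $\Pi_k(Hy\cdot\nabla)$ is symmetric, and its eigenvalues are sums of $k$ eigenvalues of $H$. Hence, by (3.7),
$$|Q|'\le-2qk\,\mu_{\min}(H)|Q|+C\varphi\big(\mathcal M(1+s)^{-3/2}+1/\Lambda_s+e^{-s/4}\big).$$
In case (I), the negative part of $\mu_{\min}$ and $1/\Lambda_s$ have bounded integrals on $[0,n]$. In case (II), the ratio $|Q|/\varphi$ is damped at a rate at least $1/(4\Lambda_s)$. In both cases, integration from a large fixed $s_1$ gives $\mathcal M\le C(s_1)+C\mathcal Ms_1^{-1/2}$. So $\|Z\|_1\le C\varphi$.

It remains to improve the spatial weight. The majorants are temperate. For $\tau_*=\min(1,W_2(x,\tau))$, the weight $W(x,\cdot)$ varies by a bounded factor on $[\tau,\tau_*]$, and $\int_\tau^{\tau_*}\mathsf k\,d\tau'/\tau'\le C$. Apply (3.2), first at points with $\tau_*=1$ and then, using the bound on $Z$, at the other points. This gives $|v|\le CW$. ∎

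### 3.3. Construction of the control

We prove Proposition 2.3. The constant $c_0$ will be decreased finitely many times.

In the fixed point arguments, bounds on unknowns include their scaled parabolic $\mathcal C^{2,1/2}$ norms on backward cylinders of radius $\sqrt\tau$. Bounds on sources include their scaled $\mathcal C^{1/2}$ norms. By the local Schauder estimates, (3.2) and Lemma 3.3 hold in these norms. Our data vanish near $\partial\mathbb B\times\{1\}$, and our sources vanish on it, so the compatibility conditions hold.

**Step 1: the fixed point.** Put $\Xi_z(x)=x+z\chi(x/3L)$. For real $z$, let $\mathcal E_z$ be the pullback of $\mathcal E$ by $\Xi_z$. Its coefficients extend holomorphically in $z$. Let
$$R=2\sqrt{An},\qquad\chi_R=\chi(y/R),\qquad\mathcal N_z(v)=\mathcal E'(\theta)v-\mathcal E_z(\theta+v).$$
We solve, with zero boundary values,
$$
\mathcal E'(\theta)v=\chi_R\mathcal N_z(v)-\big(G(\alpha+\xi\cdot x)\big)\circ\Xi_z,\qquad v(\cdot,1)=\theta\circ\Xi_z-\theta . \tag{3.9}
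$$
The initial value is holomorphic in $z$. Indeed, by interior analyticity [Fr] and scaling, $\theta(\cdot,\tau)$ extends holomorphically to a distance $c\sqrt\tau$ from the real points, with comparable bounds.

By (2.1) and (2.2), if $|v|\le\tau/10$,
$$|\mathcal N_z(v)|\le C|z|(\varepsilon+|v|/\tau)\mathbf 1_{|x|\ge L}+C|v|^2/\tau^2,$$
and the corresponding Lipschitz estimate holds. On the support of $\chi_R$ we have $\langle y\rangle^2\le Cn\mathsf k$. So Lemma 3.3(I), with $k=2$, turns (3.9) into a fixed point problem for $(v,\alpha,\xi)$ with Lipschitz constant $Cn|z|$. For $|z|<c_0/n$ it has a solution, holomorphic in $z$, with
$$
|v^z|\le C\varepsilon|z|W_2,\qquad|\alpha|+|\xi|\le C\varepsilon|z|. \tag{3.10}
$$

The operator $\chi_R\mathcal N_z'(v^z)$ has size at most
$$
C|z|\tau^{-1}\big(\varepsilon\langle y\rangle^2+\mathbf 1_{|x|\ge L}\big)\mathbf 1_{|y|\le2R}. \tag{3.11}
$$
So Lemma 3.3(I), with $k=1$, gives $\lambda(z)$ and a solution $h^z=O(W_1)$ of the linearization of (3.9), with source $(G(x-\lambda))\circ\Xi_z$ and zero data. For real $z$, the pair $(\theta+v^z,h^z)\circ\Xi_z^{-1}$ is trapped. This proves (i).

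**Step 2: proof of (ii)–(iv).** By Proposition 2.2 and the two-constants theorem,
$$
|\beta_{a,2n'}-\beta_{a,n'}|\le Ce^{-\nu n'}\qquad\text{for }|z-a|<c/n', \tag{3.12}
$$
whenever $a$ has depth $2n'$. Summing Cauchy's estimates over dyadic $n'$ gives (ii).

Apply (3.8) to $h^z-h^0$ and use (3.11). We get $|\lambda(z)-\lambda(0)-z|\le C(\varepsilon+1/L)|z|$, which gives the bound on $\nabla\lambda$. For real $z$, the function
$$\partial_{z_j}\big[(\theta+v^z)\circ\Xi_z^{-1}\big]+\partial_j\xi\cdot h^z\circ\Xi_z^{-1}$$
has zero data and is $O(\sqrt\tau\langle y\rangle^2)$. On $D_n(z)$ it solves the linearized equation with source $-G(\partial_j\alpha+\lambda\cdot\partial_j\xi)$. Lemma 3.1, with $k=1$, and the two-constants theorem give (iii).

Let $\mathcal K_j$ be the set of points of depth $2^j$. The maps $\beta_{a,2^j}$, $a\in\mathcal K_j$, agree on overlaps up to $Ce^{-\nu2^j}$. Patch them by a partition of unity of scale $c2^{-j}$ into a map $\beta_j$. Let $\chi_j$ be a cutoff of the same scale which equals $1$ near $\mathcal K_j$. The series
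$$\boldsymbol\beta=\chi_{j_0}\beta_{j_0}+\sum_{j>j_0}\chi_j(\beta_j-\beta_{j-1})$$
converges in $\mathcal C^\infty$ and satisfies (iv).

**Step 3: recovering $\theta$ from $P$.** Let $h_0^z$ solve the linearization of (3.9) with source $G\circ\Xi_z$ and zero data. In case (I) we have $\int_{e^{-n}}^1\mathsf k\,d\tau/\tau\le C$. Hence (3.11) is a perturbation of relative size $Cc_0$ in (3.2), and $|h_0^z|\le C$. The Feynman–Kac formula also gives $|h_0^z-1|\le\frac12$ for $|x|\le1$ and $\tau\le\frac12$.

In (3.9), replace $\alpha+\xi\cdot x=P+\xi\cdot(x-\lambda)$ by $(P-P')+(\xi-\xi')\cdot(x-\lambda)$, where $P',\xi'$ are free parameters. For
$$\tau\ge\max\big(e^{-n},K_0(|P'|+n|\xi'|^2)\big),$$
with $K_0$ a large constant, this problem has a solution, holomorphic in $(z,P',\xi')$, of the form
$$
v=v^z+P'h_0^z+\xi'\cdot h^z+O\big(|P'|^2/\tau+n|\xi'|^2\big). \tag{3.13}
$$
Indeed, the quadratic source is bounded by $C(|P'|^2/\tau^2+n|\xi'|^2\mathsf k/\tau)$. Its integral in (3.2) is the stated remainder, and the terms containing the remainder give a contraction. Also $|v|\le\tau/10$ for $|y|\le2R$.

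We write $\theta[z]=\theta+v$ for the choice $(P',\xi')=(P(z),\xi(z))$, which cancels the source. For real $z$, (3.1) gives
$$
\theta[z](x,\tau)=\theta(z+x,\tau)+O(e^{-n})\qquad(|y|\le R/2,\ |x|\le2). \tag{3.14}
$$
In particular, a real point at which $P$ and $\nabla P$ are $\mathcal O$ has depth $\nu n$.

**Step 4: tangential derivatives.** For a unit vector $e$, let $v_e$ solve $\mathcal E'(\theta)v_e=G(\partial_e\alpha(0)+\partial_e\xi(0)\cdot x)$ with zero data. Differentiate (3.9) and the identity $\mathcal E_z(\theta\circ\Xi_z)=0$ at $z=0$. We find that
$$\chi(x/3L)\partial_e\theta-(e\cdot\nabla_z)v^z|_{z=0}-v_e$$
has zero data and a bounded source supported in $|x|\ge\max(L,R\sqrt\tau)$. By the Feynman–Kac formula it is $O(e^{-n})$ on $B_1$. With (3.10), we obtain
$$
\partial_e\theta=v_e+O(W_2),\qquad|v_e|\le C|\partial_e(\alpha,\xi)(0)|\qquad(|x|\le1,\ \tau\ge e^{-n}). \tag{3.15}
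$$

**Step 5: the rank and the profile.** If $\mu$ is an eigenvalue of $H$, then by (3.6) the function $\hat\mu=2qs\mu$ satisfies
$$s\hat\mu'=\hat\mu-\hat\mu^2+O(1/s).$$
Suppose that $0\in S$. Then each $\hat\mu$ is bounded, so it either tends to $1$ or is $O(1/s)$. Let $\ell$ denote, for the moment, the number of eigenvalues of the first kind.

If $\nabla^2\mathbf P(0)e=0$, then (iii) and (3.15) give $He=O(e^{-s/2})$. So the rank is at least $\ell$.

For the converse, let $e$ be a unit vector in the span of the other $N-\ell$ eigenvectors of $H(n)$. Put $Z=\chi(x/L)\partial_e\theta/(\sqrt\tau\theta_\tau)$ and $Q=\Pi_1Z$. Then $\|\Pi_{\le1}Z(n)\|\le Cn^{-2}$. Let
$$\varphi=e^{-s/4}+n^{-1/2}(1+s)^{-3/2},\qquad\mathcal M=\sup_{[0,n]}|Q|/\varphi .$$
As in Lemma 3.3, $\|Z^\perp\|_1\le C\varphi(1+\mathcal M(1+s)^{-1/2})$. For large $s$ we have $2qH\le\frac5{4(1+s)}$ and $\varphi'\le-\frac3{2(1+s)}\varphi$. Therefore
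$$\Big(\frac{|Q|}\varphi\Big)'\ge\frac1{4(1+s)}\Big(\frac{|Q|}\varphi-C-C\mathcal M(1+s)^{-1/2}\Big).$$
Integrating backward from $n$ gives $\mathcal M\le C$.

Let $n\to\infty$ along a subsequence. We obtain an $(N-\ell)$-dimensional space of vectors $e$ with $|\partial_e\theta|\le C\tau^{3/4}\langle y\rangle^8$. By (3.15), Lemma 3.1 applies to $v_e$ with $k=2$. It gives $\partial_e(\alpha,\xi)(0)=\mathcal O$, so $\nabla^2\mathbf P(0)e=0$. The rank is therefore $\ell$.

We end with a profile formula. Write $x=(\bar x,\tilde x)\in\mathbb R^\ell\times\mathbb R^{N-\ell}$. Let $0$ have depth $n$ and be close to a blow-up point of rank $\ell$. Suppose that $\nabla^2P(0)e=\mathcal O$ for the unit vectors with $\bar e=0$.

At a large fixed time, the top $\ell$ numbers $\hat\mu$ exceed $\frac12$ by continuity. So they approach $1$, uniformly for $s\le n$. Together with (3.15), this shows that $2qsH$ approaches the projection on $\bar x$, for $s\le\nu n$.

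The function $\theta-\tau$ solves $\mathcal P(\theta-\tau)=0$ with $V=0$ and $B=-q\nabla\theta/\theta=o(\tau^{-1/2})$. Apply the Feynman–Kac formula from $\tau_*=W_2$, where (3.6) gives the data. The drift displaces the diffusion by $o(\sqrt{\tau_*})$. Hence
$$
\theta(x,\tau)=\tau+\frac{|\bar x|^2-2\ell\tau+o(W_2)}{4q\sigma}\qquad\text{as }\sigma\to\infty,\text{ uniformly for }\tau\ge e^{-\nu n}. \tag{3.16}
$$
At a blow-up point this is (1.2) with the same $\ell$, which proves (v). ∎

### 3.4. Construction of the Lipschitz vector fields

We prove Proposition 2.4 for $V=V_j$, using three published results.

- *Valuative criterion* [SH, §6.8]. Let $\mathcal I$ be an ideal of a Noetherian local domain. An element is integral over $\mathcal I$ if it lies in $\mathcal I\mathcal V$ for every discrete valuation ring $\mathcal V$ of the fraction field which dominates the domain.
- *Formal division* [GP, §6.4]. Order the monomials by degree and then lexicographically. Every ideal of formal power series over a field has a finite standard basis. The elements of the ideal have remainder zero on division by this basis.
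- *Lipschitz selection* [FS, Theorem 1.1]. Assign a nonempty compact convex subset of $\mathbb R^m$ to each point of a metric space. If every set of at most $2^m$ points admits a selection with Lipschitz constant $K$, then there is a global selection with Lipschitz constant $C(m)K$.

**Step 1: a formal identity at $a_0$.** Let $\Bbbk\subset\mathbb R$ be the field generated by the numbers $f[\boldsymbol\beta](a_0)$, $f\in\mathcal A$. By (2.4), the rule
$$\partial\big(f[\boldsymbol\beta](a_0)\big)=(Vf)[\boldsymbol\beta](a_0)$$
defines a derivation of $\Bbbk$. Let it act on the coefficients of power series. If $\hat f$ is the Taylor series of $f[\boldsymbol\beta]$ at $a_0$, then $\partial\hat f=V(a_0)\cdot\nabla\hat f$.

Take $4^N$ vector variables $\mathbf x=(x^1,x^2,\dots)$. Let $(F_\mu)$ list the coordinates of the $x^i$, the coordinates of the $x^i-x^{i'}$, and the series $\hat f(x^i)$ for $f\in\mathcal F$. With new variables $\zeta_\mu$, put
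$$\mathsf L_0=\sum_\mu\zeta_\mu\,\partial F_\mu .$$
Let $\mathsf L_1,\mathsf L_2,\dots$ list the products $\zeta_\mu F_\mu$ and the components of $\sum_\mu\zeta_\mu\nabla_{\mathbf x}F_\mu$.

We claim that $\mathsf L_0$ is integral over $(\mathsf L_1,\mathsf L_2,\dots)$ in $\Bbbk[[\mathbf x,\zeta]]$. The completion of a dominating discrete valuation ring has the form $\Bbbk'[[\mathsf t]]$, with $\Bbbk\subset\Bbbk'$. Since the characteristic is zero, $\partial$ extends to $\Bbbk'$. Set $\partial\mathsf t=0$. This derivation does not lower the order in $\mathsf t$. Hence
$$(\partial F_\mu)(\mathbf x(\mathsf t))+\nabla F_\mu(\mathbf x(\mathsf t))\cdot\partial\mathbf x(\mathsf t)=\partial\big(F_\mu(\mathbf x(\mathsf t))\big)$$
is divisible by $F_\mu(\mathbf x(\mathsf t))$. Multiply by $\zeta_\mu$ and sum. The valuative criterion gives the claim. Thus, for some integer $r$,
$$
\mathsf L_0^r\in(g_1,g_2,\dots), \tag{3.17}
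$$
where the $g_l$ are the monomials of degree $r$ in $\mathsf L_0,\mathsf L_1,\dots$ other than $\mathsf L_0^r$.

**Step 2: transfer to $a$.** Choose a standard basis $(G_l)$ of the ideal in (3.17), with initial exponents $\mathbf j_l$ and initial coefficients $1$. Initial terms depend only on finite truncations. So we can take the $G_l$ to be combinations of the $g_l$ with polynomial coefficients.

All coefficients of these series are values at $a_0$ of elements of $\mathcal A[1/\mathsf D_1]$, for one $\mathsf D_1\notin\mathfrak p$. Evaluate the same elements on $\beta_{a,M^4}$ at $a$. The denominator stays away from zero. By Proposition 2.3(ii), the resulting series have coefficients of degree $j$ bounded by $C^{j+1}j!$. In each $G_l$, delete the terms preceding $\mathbf j_l$ and reset the initial coefficient to $1$. Since $a$ is $n$-good, this changes finitely many coefficients by $O(e^{-M})$.

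Divide $\mathsf L_0^r$ by these series. For a vector $\mathbf r$ of positive radii, use the norm $\sum|f_{\mathbf j}|\mathbf r^{\mathbf j}/|\mathbf j|!$. The operator which replaces a multiple of an initial monomial by the same multiple of the rest of $G_l$ has norm at most
$$\max_l\sum_{\mathbf j>\mathbf j_l}|G_{l,\mathbf j}|\,\frac{\mathbf r^{\mathbf j-\mathbf j_l}}{(|\mathbf j|-|\mathbf j_l|)!}.$$
This is at most $\frac12$ if we choose first the ratios of the radii and then their common size. So the coefficients of the quotients also satisfy bounds $C^{j+1}j!$.

Up to degree $n$, the division is a unitriangular linear system with at most $n^C$ unknowns. Hence the coefficients of the remainder up to degree $n$, multiplied by $\mathsf D_1^{n^C}$, are values of elements of $\mathcal A$ of size at most $n^C$. These elements lie in $\mathfrak p$, because the remainder vanishes at $a_0$. If $C_*$ is large, the coefficients are therefore at most $e^{-M/2}$.

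Now truncate at degree $n$ and evaluate on $|\mathbf x|,|\zeta|\le c/n$. A term of degree $j\le n$ is at most $C(Cc)^j$. So the truncated quotients are bounded, and truncation respects products up to $\mathcal O$.

Moreover, the truncated Taylor series of $\beta_{a,M^4}$ differs from $\beta_{a,n}$ by $\mathcal O$. Indeed, by (3.12) the contribution of a dyadic $n'\ge n$ in degree $j\le n$ is at most $Ce^{-\nu n'}(Ccn'/n)^j\le Ce^{-\nu n'/2}$.

From now on, form the $F_\mu$, $\partial F_\mu$ and $\mathsf L_l$ with the functions $f[\beta_{a,n}](a+\cdot)$ and the vector $V[\beta_{a,n}](a)$. We have proved that $|\mathsf L_0|^r\le C\sum|g_l|+\mathcal O$. Each $\mathsf L_l$ is linear in $\zeta$, so for all $\zeta$,
$$
\Big|\sum\zeta_\mu\partial F_\mu\Big|\le C\sum|\zeta_\mu|\,(|F_\mu|+e^{-\nu n})+C\Big|\sum\zeta_\mu\nabla F_\mu\Big|. \tag{3.18}
$$

**Step 3: selection.** By (3.18) and the Hahn–Banach theorem, for each $\mathbf x$ there is $U=(U^1,U^2,\dots)$ such that
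$$|\partial F_\mu+U\cdot\nabla F_\mu|\le C(|F_\mu|+e^{-\nu n})\qquad\text{for all }\mu .$$
Thus the vectors $X=V(a)+U^i$ satisfy, at $z=a+x^i$, the convex conditions
$$|X-V(a)|\le C(|z-a|+e^{-\nu n}),\qquad|X\cdot\nabla f|\le C(|f|+e^{-\nu n})\quad(f\in\mathcal F).$$
They also satisfy $|U^i-U^{i'}|\le C(|x^i-x^{i'}|+e^{-\nu n})$.

Apply the selection theorem with $m=2N$, giving distinct points the distance $|z-z'|+e^{-\nu n}$. Finally, replace each real component $X_i$ of the selection by $\inf_{z'}(X_i(z')+C|z-z'|)$. This changes it by $\mathcal O$ and makes it Lipschitz. ∎

### 3.5. Holomorphic continuation with doubly exponential accuracy

We prove Proposition 2.5. Put $a=0$, and let $P$ be formed with $\beta_{a,n}$. We choose successively a large constant $K_1$ and small constants $c_1,\eta,\iota$. Put
$$\rho=c_1/n,\qquad J=\iota n,\qquad\tau_1=e^{-J},\qquad r_1=e^{-9J/20},\qquad\delta_0=e^{-5J/4}.$$
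Thus $r_1^3\ll\delta_0\ll\tau_1$. The exponents $\nu$, and the constants in factors $e^{CJ}$, do not depend on $\iota$. So $e^{CJ}\mathcal O=\mathcal O$ when $\iota$ is small. We write $o_\eta$ for a quantity which is as small as we wish when $\eta$ is small and $n$ is large.

Since $a$ is $n$-good, the Hessian $\nabla^2P(0)$ has $\ell$ eigenvalues bounded away from zero, and the others are $\mathcal O$. Use the corresponding orthogonal coordinates $x=(\bar x,\tilde x)$. For real $x\in B_{2\rho}$, let $x^*$ be the nearby point with the same $\tilde x$ at which $\nabla_{\bar x}P=0$. Put
$$P_*(\tilde x)=P(x^*),\qquad r=|x-x^*|,\qquad m(x)=P_*+2\delta_0+r^2/n .$$
Then
$$
|\nabla P(x^*)|=|\nabla P_*|,\qquad|\bar x^*|\le C|\tilde x|^2+\mathcal O,\qquad|\nabla^jP_*|\le C|\tilde x|^{3-j}+\mathcal O\quad(j\le2). \tag{3.19}
$$

**Step 1: a lower bound for the final profile.** Let $\epsilon'>0$ be a small constant. We claim that, if $c_1$ is small, then on $B_\rho$
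$$
m\ge\max(|P_*|,\delta_0,r^2/n),\qquad n|\nabla P_*|^2\le\epsilon'm,\qquad|\nabla\sqrt m|\le C/\sqrt n, \tag{3.20}
$$
$$
\theta^*(x)\ge cm(x)\qquad\text{whenever }m(x)\ge e^{-9J/8}. \tag{3.21}
$$

By (3.10), (3.13) and (3.14), for real $z$ and in the range of validity of these formulas,
$$
\theta(z+x',\tau)=\theta(x',\tau)+Ph_0^z+O\big(|z|W_2+|\nabla P|W_1+n|\nabla P|^2+P^2/\tau\big)+\mathcal O. \tag{3.22}
$$
Here $P$ is evaluated at $z$ and $W_k$ at $(x',\tau)$.

Suppose that $P<-\delta_0-C_1n|\nabla P|^2$ at some $z\in B_{3\rho}$, with $C_1$ large. Take $x'=0$ and $\tau=K_1|P|$. Then (3.22) gives $\theta(z,\tau)\le\tau+o(\tau)-|P|/4$. This contradicts $\theta\ge(1-o(1))\tau$. Hence
$$P\ge-\delta_0-C_1n|\nabla P|^2 .$$

Apply this inequality to $P_*$ at the point $\tilde x-C_2n\nabla P_*(\tilde x)$, where $C_2$ is a large constant. By (3.19), if $c_1$ is small, this point lies in $B_{2\rho}$. There $P_*$ has decreased by at least $\frac12C_2n|\nabla P_*|^2$, and $|\nabla P_*|$ has at most doubled. Thus
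$$P_*+\delta_0\ge(C_2/2-4C_1)\,n|\nabla P_*|^2,$$
which gives (3.20).

For (3.21), use (3.22) with $z=x^*$, $x'=x-x^*$ and $\tau=K_1m$. By (3.16), $\theta(x',\tau)\ge\tau-o(\tau)+r^2/(5qn)$. The errors in (3.22) are at most $C(c_1+\sqrt{\epsilon'}+1/K_1+o(1))m$. So $\theta(x,\tau)\ge\tau+cm$. Since $\theta^*(x)=\theta(x,\tau)-(1+o(1))\tau$, the claim follows.

**Step 2: an approximate holomorphic solution.** Let $\Omega_\eta$ be the open set of points $x+\upsilon$, with $x\in B_{\rho/2}$ real and $\upsilon\in\mathbb C^N$, such that
$$
|\upsilon|<\frac\eta n,\qquad|P(x^*+\upsilon)-P(x^*)|<\eta m,\qquad n|\nabla P(x^*+\upsilon)-\nabla P(x^*)|^2<\eta^2m. \tag{3.23}
$$
Put $\tau_x=K_1m(x)$ and $\bar\tau=\max(\tau,\tau_x)$. We construct a function $\theta^{\rm ap}$ on $\Omega_\eta\times[\tau_1,1]$, holomorphic in space, with these properties:
$$
\mathcal E(\theta^{\rm ap})=\mathcal O,\qquad\theta^{\rm ap}=\theta+\mathcal O\ \text{ in }\mathcal C^1(B_{\rho/2}), \tag{3.24}
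$$
$$
|\theta^{\rm ap}(x+\upsilon)-\theta(x)|+\sqrt{\bar\tau}\,|\nabla\theta^{\rm ap}(x+\upsilon)-\nabla\theta(x)|\le o_\eta\bar\tau, \tag{3.25}
$$
$$
\theta^{\rm ap}(x+\upsilon)=\theta[x^*+\upsilon](x-x^*)+\mathcal O\qquad\text{if }\tau\ge\tau_x. \tag{3.26}
$$

Fix $z=x+\upsilon\in\Omega_{2\eta}$. Let $R'=R/20$ and $y'=x'/\sqrt\tau$. For $|y'|\le6R'$ and $|x'|\le1$, define
$$
\vartheta^0(x',\tau)=\begin{cases}\theta[x^*+\upsilon](x-x^*+x',\tau),&\tau\ge\tau_x,\\ \theta(x+x',\tau),&\tau<\tau_x.\end{cases}
$$
Apply the Schwarz lemma to the family (3.13), in the variables $(z,P',\xi')$. By (3.20), (3.23) and (3.14),
$$
|\vartheta^0-\theta(x+\cdot)|+\sqrt\tau|\nabla\vartheta^0-\nabla\theta(x+\cdot)|\le C\eta\tau. \tag{3.27}
$$

We also have $\theta(x+x',\tau)\ge c\bar\tau$. This is clear if $\tau\ge c'm(x)$. Otherwise, for small $c'$, (3.20) gives $m(x+x')\ge m(x)/2$, and (3.21) applies. It follows that $\operatorname{Re}\vartheta^0\ge c\bar\tau$. By (2.2), we have $|\mathcal Q(\vartheta^0)|\le o_\eta$ for $\tau\le\tau_0:=\eta/n$.

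For $\tau\ge\tau_0$, the function $\theta$ is itself holomorphic on $\Omega_{2\eta}$, and we take $\theta^{\rm ap}=\theta$. For these times $\theta[\,\cdot\,]$ is defined on a ball of radius $C\eta/n$ about $x^*$. So (3.14) and the two-constants theorem give $\vartheta^0=\theta(z+\cdot)+\mathcal O$.

For $\tau\le\tau_0$, solve on $\mathbb R^N$
$$
\partial_t\vartheta-\Delta\vartheta+q\chi(y'/R')\mathcal Q(\vartheta)+1=0,\qquad\vartheta(x',\tau_0)=\chi(x')\theta(z+x',\tau_0), \tag{3.28}
$$
and put $\theta^{\rm ap}(z,\tau)=\vartheta(0,\tau)$. This problem depends holomorphically on $z$, and not on the decomposition $z=x+\upsilon$. We must show that its solution exists up to $\tau_1$.

Let $v=\vartheta-\chi(y'/3R')\vartheta^0$. Assume, for a continuity argument, that $|v|+\sqrt{\bar\tau}|\nabla v|\le c\bar\tau/2$ on $|y'|\le2R'$. By (2.1), $v$ solves a linear equation with complex coefficients $|B|\le C\bar\tau^{-1/2}$ and $|V|\le C/\bar\tau$. Summing the Duhamel series on each dyadic range of $\bar\tau$, we bound its fundamental solution from time $\tau'$ by
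$$C(\bar\tau'/\bar\tau)^C(\tau'-\tau)^{-N/2}\exp\Big(-\frac{|x'-x''|^2}{8(\tau'-\tau)}\Big).$$
Its gradient has an additional factor $\min(\tau'-\tau,\bar\tau)^{-1/2}$. On $|y'|\le2R'$, the contributions to $v$ are as follows.

- The initial value is $\mathcal O$ on $|y'|\le3R'$ and bounded elsewhere. It contributes $\mathcal O$.
- The source in $|y'|\ge3R'$ is at most $e^{CJ}$. It contributes $\mathcal O$.
- The source in $R'\le|y'|\le3R'$ is $o_\eta$. Times $\tau'\ge9\tau$ contribute $\mathcal O$, and the other times contribute $o_\eta\tau$.
- The jump of $\vartheta^0$ at $\tau_x$ contributes at most $C\eta\bar\tau$, by (3.27).

There is no source in $|y'|\le R'$. Hence $|v|+\sqrt{\bar\tau}|\nabla v|\le o_\eta\bar\tau$, which closes the argument. At $x'=0$, every contribution except the jump is $\mathcal O$. The jump itself is $\mathcal O$ when $\upsilon=0$.

Finally, $(\partial_{z_j}-\partial_{x'_j})\vartheta$ solves the linearization of (3.28), with data and source supported in $|y'|\ge R'$. So at $x'=0$ it is $\mathcal O$, together with its $x'$-gradient. Its $z$-gradient is $\mathcal O$ by Cauchy's estimate, since $\Omega_{2\eta}$ contains the $e^{-2J}$-neighborhood of $\Omega_\eta$. We may therefore replace $x'$-derivatives by $z$-derivatives in (3.28) at $x'=0$. This proves (3.24)–(3.26).

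**Step 3: exact holomorphic extension.** Let $|\alpha|+|\xi|\le e^{-C_3J}$, with $C_3$ large. By (3.2) and a contraction, (2.3) has a solution $(\theta_\beta,h_\beta)$ on $\mathbb B\times[\tau_1,1]$. It is holomorphic in $\beta$ and satisfies $\theta_\beta-\theta=O(e^{-C_3J})$.

Put $B'=B_{\rho/4}$. Consider maps $\Psi:\mathbb R^N\to\mathbb C^N$ such that
$$\operatorname{supp}(\Psi-\mathrm{id})\Subset B',\qquad\operatorname{Lip}(\Psi-\mathrm{id})<1/10,\qquad\Psi(B')\subset\Omega_\eta .$$
Call such a map admissible if it is joined to the identity by a Lipschitz homotopy of such maps, with a common compact support. Let $\Omega'$ be the union of the sets $\Psi(B')$ over all admissible $\Psi$. It is open, and its real points are those of $B'$.

Let $\mathcal X$ be the Banach space of bounded measurable functions on $\mathbb R^N\cup\Omega'$ which are holomorphic on $\Omega'$. For $f\in\mathcal X$, the function $e^{t\Delta}f$ is entire. By Stokes' theorem, for admissible $\Psi$,
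$$e^{t\Delta}f(z)=(4\pi t)^{-N/2}\int_{\Psi(\mathbb R^N)}e^{-(z-z')^2/4t}f(z')\,dz' .$$
For $z=\Psi(x)$ and $z'=\Psi(x')$ we have $\operatorname{Re}(z-z')^2\ge\frac45|x-x'|^2$. Hence
$$
\|e^{t\Delta}f\|_{\mathcal X}+\sqrt t\,\|\nabla e^{t\Delta}f\|_{\mathcal X}\le C\|f\|_{\mathcal X}. \tag{3.29}
$$

The function $v=\chi(4x/\rho)(\theta_\beta-\theta^{\rm ap})$ vanishes at $\tau=1$. On $\mathbb R^N$ it solves
$$\partial_tv-\Delta v=-q\mathbf 1_{B'}\big(\mathcal Q(\theta^{\rm ap}+v)-\mathcal Q(\theta^{\rm ap})\big)+f .$$
Outside $B'$ this equation defines $f$. In $B'$ we have $f=-\mathcal E(\theta^{\rm ap})-g(\tau)(\alpha+\xi\cdot x)$. So $f\in\mathcal X$, with norm at most $e^{(C-C_3)J}$.

By (3.25), the nonlinear term is Lipschitz with respect to $|v|/\tau+|\nabla v|/\sqrt\tau$ while this quantity is small. By (3.29), Duhamel's formula is then a contraction for the norm
$$\sup_\tau\tau^{C'}\big(\|v\|_{\mathcal X}+\sqrt\tau\|\nabla v\|_{\mathcal X}\big),$$
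if first $C'$ and then $C_3$ are large. By uniqueness, its fixed point restricts to $v$ on $\mathbb R^N$. Thus $\theta_\beta$ extends holomorphically to $\Omega'$. The same holds for $h_\beta=\lambda\partial_\alpha\theta_\beta-\nabla_\xi\theta_\beta$, with bounds $e^{CJ}$. For $\alpha=\xi=0$ we get $\theta=\theta^{\rm ap}+\mathcal O$ on $\Omega'$.

**Step 4: the set $\Omega'$ contains rotated balls along the complexified $Y$.** Let $\gamma_n(w)$ be the holomorphic solution of $\phi[\beta_{a,n}]=0$ with projection $w$. For real $w$ it equals $\gamma(w)+\mathcal O$. From now on $|w|<\varrho=c/n$, with $c\ll\eta$.

Let $\Phi_{\mathsf t}$ be the time-one flow of $\sum\mathsf t_jX_j$, for $\mathsf t\in\mathbb C^d$ with $|\mathsf t|\le C\varrho$. By Proposition 2.4, $\operatorname{Lip}(\Phi_{\mathsf t}-\mathrm{id})\le C\varrho$ and
$$
|f(\Phi_{\mathsf t}z)-f(z)|\le C\varrho|f(z)|+\mathcal O\qquad(f\in\mathcal F). \tag{3.30}
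$$
The map $\mathsf t\mapsto\operatorname{pr}\Phi_{\mathsf t}(0)-\mathsf t$ has a small Lipschitz constant. So we can choose $\mathsf t$ with $\operatorname{pr}\Phi_{\mathsf t}(0)=w$. By (3.30), $\Phi_{\mathsf t}(0)=\gamma_n(w)+\mathcal O$, and every $f\in\mathcal F$ is $\mathcal O$ at $\gamma_n(w)$.

In particular, $\nabla^2P(\gamma_n(w))$ is $\mathcal O$ on the kernel $E(w)$ of its first $\ell$ rows. The Gram–Schmidt process for the bilinear product gives a holomorphic complex orthogonal matrix $U(w)=I+O(\varrho)$ which maps $\{\bar x=0\}$ onto $E(w)$. It is real for real $w$. We claim that
$$
z+U(w)B_{r_1}\subset\Omega'\qquad\text{if }|z-\gamma_n(w)|<\tau_1. \tag{3.31}
$$

For $\upsilon=\Phi_{\mathsf t}(x)-x$ we have $x^*+\upsilon=\Phi_{\mathsf t}(x^*)+O(\varrho r)$. By (3.20) and (3.30), the last two quantities in (3.23) are at most $C\varrho m$ and $C(n\varrho)^2m$. The same holds with $\mathsf t$ replaced by any smaller multiple. Hence
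$$\Psi(x)=\Phi_{\mathsf t\chi(16x/\rho)}(x)$$
is admissible.

Now deform $\Psi$ linearly to $\Psi+\chi(x/r_1)(z+Ux-\Psi)$. The Lipschitz condition is preserved. Let $|x|\le2r_1$. For both choices $\upsilon=\Psi(x)-x$ and $\upsilon=z+Ux-x$, the point $x^*+\upsilon$ is within $Cr_1$ of $\gamma_n(w)$ and within $C(\varrho r+r_1^2)$ of $\gamma_n(w)+E(w)$. For the first choice this follows from $|\nabla P(\Phi_{\mathsf t}x^*)|\le Cr_1^2$. For the second it follows from (3.19). These conditions are convex, and they imply
$$
|\nabla P(x^*+\upsilon)|\le C(\varrho r+r_1^2),\qquad|P(x^*+\upsilon)|\le C(\varrho^2r^2+r_1^3). \tag{3.32}
$$
Since $r_1^3\ll\delta_0$, condition (3.23) holds throughout the deformation. This proves (3.31).

We need two estimates on $\theta_w(x,\tau):=\theta(\gamma_n(w)+U(w)x,\tau)$, for $|x|<r_1$ and $\tau_1\le\tau\le2\tau_1$:
$$
|\theta_w(\bar x,0,\tau)-\theta(\bar x,0,\tau)|\le o_\eta(\tau+|\bar x|^2)/n, \tag{3.33}
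$$
$$
|\theta_w(\bar x,\tilde x,\tau)-\theta_w(\bar x,0,\tau)|\le Ce^{-J/4}\tau_1. \tag{3.34}
$$
If $\tau<\tau_x$, then $m\le Cr^2/n$, and (3.33) follows from (3.25). If $\tau\ge\tau_x$, it follows by inserting (3.10) and (3.32) in (3.13) and using (3.26).

For real $w$, the point $\gamma_n(w)$ has depth $\nu n$. Estimate (3.15) at this point gives $|\nabla_{\tilde x}\theta_w|\le CW_2$. So the left side of (3.34) is at most $Cr_1^3=Ce^{-27J/20}$. For complex $w$ it is bounded. The two-constants theorem with exponent $19/20$ gives (3.34), after decreasing $\varrho$ by a fixed factor. The same argument applies to $\sqrt{\tau_1}$ times the gradient.

**Step 5: continuation for an exponentially long time.** In this step we use the coordinate $x$ in $z+\sqrt{\tau_1}\,U(w)x$, and we rescale $\tau_1$ to $1$. Put $L_1=e^{J/20}/20$. We take the parameters in the region
$$
|w|<\varrho,\qquad|z-\gamma_n(w)|<e^{-C_4J},\qquad|\beta-\beta_{a,n}(z)|<e^{-C_4J}, \tag{3.35}
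$$
with $C_4$ large.

Let $\Theta(x)$ be the rescaled value of $\theta_\beta$ at time $1$. Let $\bar\Theta(\bar x)$ be the rescaled value of $\theta_w(\bar x,0,\tau_1)$. By (3.34) and the Schwarz lemma,
$$\|\Theta-\bar\Theta\|_{\mathcal C^1(B_{10L_1})}\le Ce^{-J/4}.$$

We first continue $\bar\Theta$ in dimension $\ell$. If $\ell=0$, a constant multiple of $g$ in the source makes the solution equal to $\tau$ for $\tau\le\frac12$.

If $\ell\ge1$, there is a solution of (1.1) in $\mathbb R^\ell$ which blows up at the origin and satisfies (1.2) with this $\ell$ [MZ1]. Let $\hat\theta$ be the associated function $\theta$, rescaled by $\tau_1$. It satisfies (2.2) with $L=L_1$, and the hypothesis of Lemma 3.3(II) on every interval. By (3.16), $\hat\theta$ is comparable to $\tau+|\bar x|^2/(J+\sigma)$.

By (3.16), applied to both solutions, and by (3.33),
$$|\bar\Theta-\hat\theta(\cdot,1)|\le o_\eta W/J,$$
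where $W$ is the weight of case (II). The same bound holds in $\mathcal C^{2,1/2}$ on unit balls. This follows from (3.34) and interior estimates for the difference of two solutions.

Here we measure Hölder norms on cylinders of radius $c\min(1,\sqrt{\hat\theta})$. If $|v|\le\mathcal MW/J$ with $\mathcal M$ small, then $|v|\le C\mathcal M\hat\theta$. The quadratic term in (2.1) is then at most
$$\frac{C|v|^2}{\hat\theta\min(1,\hat\theta)}\le C\mathcal M^2\,\frac WJ\Big(1+\frac{\mathsf k}\tau\Big).$$
Use Lemma 3.3(II) with the initial value $\chi(\bar x/3L_1)(\bar\Theta-\hat\theta)$. A contraction gives a solution $\bar\vartheta=\hat\theta+o_\eta W/J$ with an affine source, for $s\le n^\sharp$. The constants are independent of $n^\sharp$. In both cases,
$$
\operatorname{Re}\bar\vartheta\ge\tfrac34\tau,\qquad\sqrt\tau\,|\nabla\bar\vartheta/\bar\vartheta|\le\min\big(\varepsilon_0/2,\ C\langle y\rangle^C/(1+s)\big). \tag{3.36}
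$$

Next let $R^\sharp=2\sqrt{An^\sharp}$, and solve on $\mathbb R^N$
$$\partial_tv-\Delta v+q\chi(y/R^\sharp)\big(\mathcal Q(\bar\vartheta+v)-\mathcal Q(\bar\vartheta)\big)=g\pi,\qquad v(\cdot,1)=\chi(x/L_1)(\Theta-\bar\Theta).$$
A loss of a power of $n^\sharp$ is harmless here. Consider the linearized problem, for $k=1$ or $2$, with data and source of norm at most $1$. Impose $\Pi_{<k}Z(n^\sharp)=0$. By (3.5), this determines $\pi$, and $|\pi|\le C$. By (3.4) and (3.36), $Q=\Pi_kZ$ satisfies
$$\|Z^\perp(s)\|_1\le C+C\sup_{s'}e^{-|s-s'|/3}|Q(s')|,\qquad|Q'|\le C+C\|Z\|_1/(1+s).$$
Using the weight $(3C'+s)^{C'}$ with $C'$ large, we conclude that $\|Z\|_1\le(n^\sharp)^C$.

The quadratic terms have norm at most $(n^\sharp)^C\|Z\|_1^2$. Choose $n^\sharp=e^{cJ}$, with $c$ small. A contraction gives $v$, with $\|v/\tau\|_1\le e^{-J/8}$. The linear estimate with $k=1$ then continues $h_\beta$, with a source which is a constant multiple of $g$, and with bounds $e^{CJ}$.

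Return to the original variables. We have constructed $\tilde\beta=(\tilde\alpha,\tilde\xi,\tilde\lambda)$, holomorphic on (3.35) and bounded by $e^{CJ}$, with the following property. For real parameters, add the sources
$$
g(\tau/\tau_1)\big(\tilde\alpha+\tilde\xi\cdot(x-z)/\sqrt{\tau_1}\big),\qquad g(\tau/\tau_1)\,\tilde\lambda/\sqrt{\tau_1} \tag{3.37}
$$
to the two equations of (2.3). The resulting system has a solution trapped on $D_{n^\sharp}(z)$, with constant $e^{CJ}$.

**Step 6: removing the additional sources.** We solve $\tilde\beta(w,z,\beta)=0$ for $\beta$.

First let $w,z$ be real and let $\beta=\beta_{a,n}(z)$. By (3.1), the solution of Section 3.3 agrees with $(\theta_\beta,h_\beta)$ up to $\mathcal O$ on $D_{n/16}(z)$, for $\tau\ge\tau_1$. Rescale $\tau_1$ to $1$, and apply Proposition 2.2(i) to the two continuations on $D_{\nu n}$. This gives
$$
\tilde\beta(w,z,\beta_{a,n}(z))=\mathcal O. \tag{3.38}
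$$
By the two-constants theorem, (3.38) holds for complex parameters too. By the Schwarz lemma, $|\tilde\beta|\le n^{-3}$ when $|\beta-\beta_{a,n}(z)|<e^{-C_5J}$, with $C_5$ large.

Now repeat Step 1 of Section 3.3, adding the pullbacks of the sources (3.37) multiplied by $\chi_R$. Their norm in Lemma 3.3(I) is at most $Cn|\tilde\beta|$. So the contraction is unchanged for $|\tilde\beta|<c/n^2$. It gives a bounded holomorphic control $\beta_{a,n}(z,\tilde\beta)$. By Proposition 2.2(i) at real points, and then the two-constants theorem,
$$\beta=\beta_{a,n}\big(z,\tilde\beta(w,z,\beta)\big)+\mathcal O .$$
Differentiate in $\beta$ and use Cauchy's estimates. We find that $\partial_\beta\tilde\beta$ is invertible, with inverse bounded by $Cn^2$. The second derivatives of $\tilde\beta$ are bounded by $e^{CJ}$. So (3.38) and the implicit function theorem give a holomorphic solution
$$\beta_w^\sharp(z)=\beta_{a,n}(z)+\mathcal O$$
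of $\tilde\beta=0$, for $|z-\gamma_n(w)|<2\delta$, where $\delta=e^{-CJ}$. It is real at real points. By Step 5 it satisfies (ii).

If $\iota$ is small, Cauchy's estimates give $\phi[\beta_w^\sharp]=\phi[\beta_{a,n}]+\mathcal O$ in $\mathcal C^1$. The implicit function theorem then gives $\gamma^\sharp(w)=\gamma_n(w)+\mathcal O$. Property (i) follows from Proposition 2.3(iv). This proves Proposition 2.5 and completes the proof of Theorem 1.1. ∎
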